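# No jump for 2-D avalanches: Continuity of the hysteresis loop on the Voronoi lattice at every disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** Simulations of the non-equilibrium random-field Ising model on a Voronoi lattice suggest that it has no transition at positive disorder in two dimensions, but they cannot reach weak disorder. We prove that there is no macroscopic avalanche at any positive disorder. The magnetization is continuous in the field, the largest avalanche flips a vanishing fraction of the spins, and the state does not depend on the boundary conditions at infinity. The proof follows pinned domain walls from one length scale to the next. The lattice poses two obstacles: its coordination is unbounded, and the dynamics is not monotone in the positions of the sites. We overcome them with a correlation inequality and a gluing inequality, both uniform in the scale.

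---

We consider the nucleated non-equilibrium random-field Ising model (NE-RFIM) on the planar Poisson–Voronoi lattice, as simulated by Hayden, Raju and Sethna [1], and prove that its hysteresis loop has no jump for any disorder $r>0$.

In the NE-RFIM [2], a slowly rising field flips spins in avalanches. The critical disorder $r_c$ is the value below which one avalanche flips a finite fraction of the sample. Several questions about two dimensions have remained unsettled.

- *Is the critical disorder positive?* Early simulations allowed $r_c=0$ [3], while larger ones on the square lattice gave $r_c\approx0.54$ [4]. Ref. [1] used a Voronoi lattice to suppress faceting. It fitted the avalanche cutoff to $\Sigma\sim\exp[\mathrm{const}/(r-r_c)]$ over a decade of disorder and found $r_c$ zero or slightly negative. Such fits cannot exclude a transition below the simulated range. Our theorem does.

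- *Does coordination matter more than dimension?* It has been proposed that lattices with coordination at least four have a transition [5]. The Voronoi lattice has mean coordination six, and has no jump.

- *Does the equilibrium rounding of the transition survive out of equilibrium?* The Aizenman–Wehr argument [6] rests on a free energy, which the driven state does not minimize. The closest rigorous work is by Ding, Yang and Zhuang [7]. They prove that the square-lattice ground state has no macroscopic avalanche, and leave the driven model open at weak disorder. We settle the driven problem on the Voronoi lattice.

Pinned walls were used by Drossel and Dahmen to study front propagation [8]. To show that walls cannot be too crooked, we adapt the path-length argument of Bollobás and Riordan [9] (see also [10]). We join walls by local modification, as in percolation on slabs [11,12].

The random lattice calls for two further steps. Adding a site can stabilize some spins and destabilize others, so Harris's inequality [13] is available only on a fixed lattice. We therefore bound the lattice-to-lattice fluctuations of the *logarithm* of a crossing probability; fluctuations of the probability itself were bounded for Voronoi percolation in [14]. Also, walls may meet at sites of very high coordination, where a modification is expensive. We pay for it with the rarity of such places.

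Section I defines the model and states the theorem. Section II carries out the multiscale analysis, and Section III deduces the theorem. The two inequalities are proved in the appendices.

## I. Model definition

The sites form a Poisson process $\Pi$ of unit intensity in the plane. Two sites are neighbors if their closed Voronoi cells share an edge, and $d_v$ is the number of neighbors of $v$. Bonds have strength one. The fields $h_v$ are independent centered Gaussians of standard deviation $r>0$. A site $v$ is *unstable against* a set $A$ of up spins if

$$2n_v(A)-d_v+H+h_v>0, \tag{1}$$

where $n_v(A)$ counts its neighbors in $A$. A set is *stable* if no site outside it is unstable against it. Flipping unstable spins in any order produces the smallest stable set containing the initial one. So if $H$ rises from $-\infty$ with all spins down, the up spins at field $H$ form the smallest stable set $U=U(H)$. The magnetization is $m(H)=2\,\mathbb E|U(H)\cap[0,1]^2|-1$.

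The *sites of* a region are those whose cells meet it. For a square $\Lambda$, let $U_\Lambda$ be the up set when only sites of $\Lambda$ may flip. Let $U_\Lambda^+$ be the smallest stable set containing all other sites. As $\Lambda$ grows, $U_\Lambda$ increases to $U$, and $U^+_\Lambda$ decreases to a set $U^+\supseteq U$.

**Theorem.** *Let $r>0$.*

(a) *For each $H$, almost surely $U^+=U$.*

(b) *The function $m$ is continuous on $\mathbb R$.*

(c) *On the $L\times L$ torus, the magnetization per spin $m_L$ satisfies $\sup_H|m_L(H)-m(H)|\to0$ in probability. The largest avalanche of the whole sweep has $o(L^2)$ spins in probability.*

Until Section III, $r$ and $H$ are fixed. Constants may depend on them, but never on the length scale. We write $Q(z,t)=z+[-t,t]^2$. Rectangles are closed and axis-parallel, and diameters use the maximum norm. We discard the null event that the tessellation is not in general position with respect to the figures used.

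Call $v$ a *seed* if $h_v+H>d_v$ and a *blocker* if $h_v+H\le-d_v$. Seeds are always unstable, and blockers never are. For some constant $\kappa$,

$$\mathbb P(v\text{ is a seed}\mid\Pi),\ \ \mathbb P(v\text{ is a blocker}\mid\Pi)\ \ge\ e^{-\kappa d_v^2}. \tag{2}$$

Say that $\Pi$ is *$w$-dense around $F$* if every point within $3w$ of $F$ is within $w$ of a site. This depends only on the sites within $4w$ of $F$. When it holds, a cell meeting $F$ at $z$ lies within $2w$ of $z$, by convexity, and these same sites determine it.

**Restricted avalanches.** Fix a square $\Lambda$ and the *background* $B=U_\Lambda$. A site is *live* if it is neither in $B$ nor a blocker. For a rectangle $\Omega\subseteq\Lambda$, two sites are *$\Omega$-neighbors* if their common edge meets $\Omega$.

The avalanche $A_\Omega(S)$ from a source $S\subset\Omega$ is built one site at a time. We may add any live site of $S$. We may also add any live site of $\Omega$ that is unstable against $B$ together with its $\Omega$-neighbors already added. Every added site is joined to a site of $S$ within the avalanche.

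We write $S\nrightarrow T$ if $A_\Omega(S)$ contains no site of $T$. The stronger event $\mathrm{Seal}(S,T)$ says that no path in $\Omega$ from $S$ to $T$ is covered by cells of $B\cup A_\Omega(S)$. This union increases with the fields and with $\Lambda$, so $\mathrm{Seal}(S,T)$ is decreasing in both.

**Pinned curves.** Let $\gamma$ be an oriented simple curve along Voronoi edges. It is *pinned* if no site bordering it on the right is unstable against $B$ together with that site's neighbors across $\gamma$. Such a site cannot be in $B$. Pinning is inherited by subcurves and by smaller backgrounds.

If a pinned curve cuts $\Omega$ in two, with $S$ on its left and $T$ on its right, then $\mathrm{Seal}(S,T)$ holds. Indeed, the avalanche never adds a site on the right, and the right-hand sites along $\gamma$ are not in $B$.

## II. Renormalization analysis

### A. Recursion for pinned curves

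Set $b=300$, $N=b^3$ and $\theta=1/(7N)$. Let $\Omega_a=[-a,a]\times[0,3a]$ and $I=[-\theta a,\theta a]\times\{0\}$. With the background taken in the concentric square of half-width $100a$, define the following events in $\Omega_a$:

$$\mathcal H=\mathrm{Seal}(\text{bottom},\text{top}),\qquad \mathcal V_{\rm out}=\mathrm{Seal}(I,\text{left}),\qquad \mathcal V_{\rm in}=\mathrm{Seal}(\text{left},I).$$

A *copy* is an image under a translation and a symmetry of the square. Put $g(a)=\mathbb P(\mathcal V_{\rm out})+\mathbb P(\mathcal V_{\rm in})$.

Let $\mathcal P(z,s,\ell)$ be the event that $Q(z,s)$ contains a curve of diameter at least $s$ and length at most $\ell$, pinned in the background of $Q(z,100s)$. Write $u(s,\ell)$ for its probability, and $u(s)=u(s,\infty)$.

**Lemma 1.** *For large $s$ and all $\ell$,*

$$u(bs)\le C_1\left[u(s)^2+2e^{-s}\right], \tag{3}$$

$$u(bs,N\ell)\le C_1\left[u(s,\ell)^2+2e^{-s}\right]+C_2\sup_{s\le a\le2s}g(a). \tag{4}$$

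*Proof.* Any curve of diameter at least $s$ has a subcurve of diameter $s$ inside some $Q(z,s)$ with $z\in s\mathbb Z^2$. A curve realizing $\mathcal P(0,bs,\infty)$ has two points at least $bs$ apart. Take a subcurve of diameter $8s$ through each. These give events $\mathcal P(z,s,\infty)$ and $\mathcal P(z',s,\infty)$ with $|z-z'|_\infty>208s$.

Except with probability $e^{-s}$, $\Pi$ is $s$-dense around $Q(z,100s)$, and then the first event depends only on $Q(z,104s)$. The same holds at $z'$. Independence and a union bound over $z,z'$ give (3).

For (4), we show that either one of a bounded list of copies of $\mathcal V_{\rm in},\mathcal V_{\rm out}$ with $a\in[s,2s]$ occurs, or each of the two subcurves has $N$ non-overlapping pieces of diameter at least $s$. In the latter case each has a piece of length at most $\ell$, and the preceding argument applies.

After a quarter turn if needed, the subcurve has vertical extent $8s$. Ignoring orientation, it contains a curve that starts at $(x_0,y_0)$ with $y_0\in s\mathbb Z$, stays above this height, and rises by at least $7s$. Let $x_1\in\theta s\mathbb Z$ be nearest to $x_0$. For $0\le j\le N$, consider the rectangles

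$$\Omega_{a_j}+\big(x_1+3(-1)^j\theta s,\ y_0\big),\qquad a_j=s+7j\theta s\in[s,2s].$$

They are nested, and the curve leaves each of them.

For even $j$, the curve starts to the left of the copy of $I$. If it first exits through the top or the right side, it separates the left side from $I$. Then a copy of $\mathcal V_{\rm in}$ or $\mathcal V_{\rm out}$ occurs, according to its orientation. Otherwise it exits on the left. For odd $j$ the mirror statement holds. So if none of these copies occurs, the successive exits alternate between left and right, which gives the $N$ pieces. ∎

**Proposition 1.** *At least one of the following holds.*

(I) *For some $s_0$, $\sum_k u(b^ks_0)<\infty$.*

(II) *Along a sequence $a\to\infty$, both $\mathbb P(\mathcal H)$ and one of $\mathbb P(\mathcal V_{\rm in})$, $\mathbb P(\mathcal V_{\rm out})$ stay bounded away from zero.*

*Proof.* Suppose $\liminf u(s)=0$. Choose a large $s_0$ with $u(s_0)\le1/(4C_1)$. Induction with (3) gives $u(b^ks_0)\le2^{-k}/(4C_1)$, which is (I).

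Suppose instead that $u(s)$ is bounded below for large $s$. A pinned curve of diameter $2.2a$ crosses one of boundedly many copies of $\Omega_a$ from its left side to its right side. This produces a copy of $\mathcal H$, so $\mathbb P(\mathcal H)$ is bounded below for large $a$.

It remains to exclude $g(a)\to0$. Assume it, and fix $0<\varepsilon\le1/(2C_1)$. Take $s_0$ so large that the error terms in (4) total at most $\varepsilon/2$ for all $s\ge s_0$. Since $u(s_0,s_0/2)=0$, induction gives

$$u(b^ks_0,\ b^{3k}s_0/2)\le\varepsilon\quad\text{for all }k.$$

The total length of Voronoi edges in $Q(0,b^ks_0)$ has mean $O(b^{2k}s_0^2)$. By Markov's inequality, $u(b^ks_0)\le2\varepsilon$ for large $k$. As $\varepsilon$ is arbitrary, this contradicts the lower bound. ∎

### B. Combining barriers

The next lemma replaces Harris's inequality for the lattice-averaged measure. It is proved in Appendix B.

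**Lemma 2.** *Along a sequence $a\to\infty$, take a fixed number of copies of events from $\mathcal H,\mathcal V_{\rm in},\mathcal V_{\rm out}$, each with probability bounded away from zero. Then the probability of their intersection is bounded away from zero for large $a$.*

Avalanches cooperate: two sources may together reach a target that neither reaches alone. In the plane this can be prevented at bounded cost, as we prove in Appendix C. In the following statement, all regions are fixed figures dilated by $a$, and all events use one background.

**Lemma 3.** *Let $S_1,\dots,S_k$ be consecutive closed arcs of $\partial\Omega$, and let $T_0$ be another closed arc. Let $T_1\subset\Omega$ be empty, or compact, connected and meeting $T_0$. Put $T=T_0\cup T_1$. Let $T'$ consist of $T_0$ and the points of $\Omega$ within $a$ of $T_1$, and assume it is disjoint from the $S_i$.*

*Let $\mathcal E$ be a finite intersection of events of type $\nrightarrow$ in rectangles inside $\Lambda$, each with disjoint compact source and target. Then, for some $c>0$ independent of $a$,*

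$$\mathbb P\Big(\Big\{\bigcup_iS_i\nrightarrow T\Big\}\cap\mathcal E\Big)\ \ge\ c\,\mathbb P\Big(\bigcap_i\{S_i\nrightarrow T'\}\cap\mathcal E\Big)-o(1).$$

### C. Screening the boundary

**Proposition 2.** *In case (II), let $\Lambda=Q(0,40a)$. Along the sequence, with probability bounded away from zero, $U_\Lambda^+$ and $U_\Lambda$ agree on the sites of $Q(0,10a)$.*

*Proof.* Define

$$\Omega=[-10a,20a]\times[-30a,30a],\qquad D=\{-10a\}\times[-20a,20a],$$

and let $S$ be the closure of $\partial\Omega\setminus D$. A star denotes reflection in the vertical axis. Put $T=Q(0,10a)\cup D^*$.

Cut $S$ and $S^*$ into a fixed number of straight pieces of length at most $\theta a$. Call a piece $P$ of $S$, with midpoint $z$, *confined* if

$$P\nrightarrow\{y\in\Omega:|y-z|_\infty\ge5a\}\quad\text{in }\Omega,$$

and likewise for pieces of $S^*$ in $\Omega^*$.

*Step 1: all pieces are confined with probability bounded below.* Every copy of $\Omega_a$ used here lies in $\Lambda$, and its own background square contains $\Lambda$. Its Seal events therefore imply those for the common background $U_\Lambda$.

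We use one geometric fact. If a cell meets $\Omega_a$ but not its left, top or right side, then by convexity its part in the upper half-plane lies in $\Omega_a$.

Suppose $\mathbb P(\mathcal V_{\rm out})$ is bounded below. For each piece $P$, place a copy of $\Omega_a$ facing into $\Omega$, with $I\supset P$ centered at $z$. By Lemma 2, with probability bounded below, the avalanche from $I$ misses the left, top and right sides in all these copies. Induction on the order of addition, with the geometric fact, gives $A_\Omega(P)\subseteq A_{\Omega_a}(I)$. Hence $P$ is confined.

Suppose instead that $\mathbb P(\mathcal V_{\rm in})$ is bounded below. For each piece, draw the four axis-parallel lines at distance $4a$ from $z$. Cover their parts in $\Omega$ by copies of $I$, with the corresponding copies of $\Omega_a$ facing $z$. By Lemma 2, with probability bounded below, each of the left, top and right sides separately misses $I$ in all these copies. Apply Lemma 3 to each copy in turn, keeping the other events in $\mathcal E$. With probability bounded below, the *union* of the three sides misses $I$ in every copy.

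On this event, suppose $A_\Omega(P)$ reaches one of the lines, first at a site $v$ of some copy of $I$. Consider the sites of the corresponding $\Omega_a$ added up to and including $v$. Each either is a site of the three sides or, by the geometric fact, has all its previously added $\Omega$-neighbors as $\Omega_a$-neighbors. By induction they all belong to the avalanche from the three sides in $\Omega_a$. This includes $v$, a contradiction. So $P$ is confined.

*Step 2: joining the pieces.* Every piece of $S$ is at distance at least $10a$ from $T$. Apply Lemma 3 in $\Omega$, with $T_0=T\cap\partial\Omega$ and $T_1=T$, and then in $\Omega^*$. With probability bounded below,

$$S\nrightarrow T\ \text{ in }\Omega\qquad\text{and}\qquad S^*\nrightarrow T^*\ \text{ in }\Omega^*. \tag{5}$$

With probability tending to one, no cell meets both $D$ and $D^*$.

*Step 3: the two events close each other's gaps.* Start from $U_\Lambda$, turn up all sites that are not sites of $\Lambda$, and relax to $U^+_\Lambda$. Suppose a site of $T\cup T^*$ flips, and let $v$ be the first. Since $D\subset T^*$ and $D^*\subset T$, we may assume by symmetry that $v$ is a site of $T$ but not of $D$.

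No site of $D$ has flipped before $v$. So each site of $\Omega$ flipped up to and including $v$ either is a site of $S$ or has its cell in the interior of $\Omega$. By induction all of them lie in $A_\Omega(S)$. This contradicts (5). ∎

## III. Critical disorder

*Proof of Theorem (a).* The event $\{U^+=U\}$ is translation invariant. By ergodicity it suffices to show that it has positive probability.

In case (II), it holds whenever the event of Proposition 2 occurs at infinitely many scales. That has positive probability, by the reverse Fatou lemma.

In case (I), put $s_k=b^ks_0$. A curve pinned in the background $U$ is pinned in every $U_\Lambda$. By Borel–Cantelli, almost surely, for all large $k$, $Q(0,s_{k+1})$ contains no such curve of diameter at least $s_k$. Hence there is no unbounded pinned curve. Also, for some large $n$, with probability at least $1/2$ no closed pinned curve surrounds $Q(0,n)$.

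Let $U^n$ be the smallest stable set containing the sites of $Q(0,n)$. It contains $U$, so its interfaces, oriented with up spins on the left, are pinned in the background $U$. Its cluster covering $Q(0,n)$ is therefore unbounded with probability at least $1/2$.

Given $\Pi$, the sites of $Q(0,n)$ are all seeds with positive probability, independently of $U^n$, and in that case $U=U^n$. So with positive probability $U$ has an unbounded cluster. As there is no unbounded interface, all down clusters are then finite.

The complement of a finite down cluster is stable, so the cluster is disjoint from $U^+_\Lambda$ for large $\Lambda$. Thus $U^+=U$ with positive probability. ∎

*Proof of (b).* Define $m_n^-$ and $m_n^+$ like $m$, using $U_{Q(0,n)}$ and $U^+_{Q(0,n)}$. Each involves finitely many inequalities (1), and at a given $H$ there is almost surely no tie. By dominated convergence, $m_n^\pm$ are continuous.

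We have $m_n^-\uparrow m$, and $m_n^+\downarrow m$ by (a). So $m$ is both lower and upper semicontinuous. ∎

*Proof of (c).* Fix $H$ and $n$, and tile the torus by unit squares. For each, let $\Lambda$ be the concentric square of half-width $n$. If the sites are $n$-dense around $\Lambda$, the number of up spins in the unit square lies between its values for $U_\Lambda$ and $U_\Lambda^+$. Otherwise it lies between zero and the number of sites in the square.

Both bounds have finite range of dependence and finite variance. Their spatial averages converge to their means as $L\to\infty$. By (a), both means tend to $(1+m(H))/2$ as $n\to\infty$. Hence $m_L(H)\to m(H)$ in probability.

The functions are monotone, and $m$ is continuous with limits $\pm1$, so the convergence is uniform. An avalanche flips its spins at a single field, so the fraction it flips is at most $\sup_H|m_L-m|$. ∎

## IV. Conclusions

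The NE-RFIM on the Voronoi lattice has no macroscopic avalanche at any positive disorder. In the notation of Ref. [1], $r_c\le0$. The proof uses only (2) and the absence of atoms, so it also covers two-sided exponential and Cauchy fields.

We have not bounded the cutoff $\Sigma(r)$ or tested its transcritical form. Nor do we decide whether it diverges as $r\to0$, which is what distinguishes $r_c=0$ from the negative fitted values.

## Appendix A: Shields

Fix a rectangle $\Omega$ and $x\in\mathbb Z^2$. Let $R\ge R_0$ be a power of two, with $R_0$ a large power of two. Put $w=(\log R)^{2/3}$, and consider the radii $t=R+20jw$ for integers $1\le j\le R/(20w)-1$.

The contour $C_t$ is $\partial Q(x,t)$, with one addition. If $Q(x,t)$ meets $\partial\Omega$, we include the part of $\partial\Omega$ in $Q(x,t+2w)\setminus Q(x,t)$. Call $t$ *cheap* if $\Pi$ is $w$-dense around $C_t$ and

$$\sum_{v\text{ site of }C_t}d_v^2\le KR.$$

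Let $\mathcal G_{x,R}$ be the event that some radius is cheap.

**Lemma 4.** *For a suitable constant $K$, $\ \mathbb P(\mathcal G_{x,R}^c)\le\exp[-cR(\log R)^{1/3}]$.*

*Proof.* Cheapness depends only on sites within $4w$ of $C_t$, so different radii are independent. It suffices to show that each fails with probability at most $R^{-1/2}$.

Denseness fails with probability $O(Re^{-cw^2})$. Cut $C_t$ into $O(R)$ segments of length at most one, and let $Y_i$ be the sum of $d_v^2$ over the sites of segment $i$.

Let $\rho$ be the least positive integer for which $\Pi$ is $\rho$-dense around that segment. Then $Y_i$ is at most the cube of the number of sites within $4\rho$ of it. Since $\rho$ has Gaussian tails, $\mathbb EY_i^2\le C$.

Multiply $Y_i$ by the indicator of $w$-denseness around its segment. Each resulting variable is independent of all but $O(w)$ others. Their sum has mean $O(R)$ and variance $O(Rw)$, so for large $K$ it exceeds $KR$ with probability $O(w/R)$. ∎

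On $\mathcal G_{x,R}$, take the smallest cheap $t$ and write $Q=Q(x,t)$. The *shield* is the set of sites of $C_t$. A site is *inner* if its cell lies in the interior of $Q$. The *core* is the configuration of points and fields in $Q(x,R)$. The following properties come from denseness and (2).

1. The event $\mathcal G_{x,R}$ and the shield depend only on the points in $Q(x,2R)\setminus Q(x,R)$. Shield and inner cells lie in $Q(x,2R)$.
2. Core sites are inner, and all neighbors of inner sites are inner or on the shield. Non-inner cells do not depend on the core.
3. Given $\Pi$, any prescribed pattern of seeds and blockers on the shield has probability at least $c_R=e^{-\kappa KR}$. We then call the shield *frozen*.
4. No avalanche contains a site of a frozen shield. On non-inner sites, the background and all avalanches are then unaffected by the core and by the inner fields.

Let $R_x$ be the least $R\ge R_0$ for which $\mathcal G_{x,R}$ holds. Put $\mathcal B_{x,R}=\mathcal G_{x,R/2}^c$ for $R>R_0$, and let $\mathcal B_{x,R_0}$ be the sure event. Then $\{R_x=R\}\subseteq\mathcal G_{x,R}\cap\mathcal B_{x,R}$, and $\mathcal B_{x,R}$ depends only on the core. By Lemma 4, $\mathbb P(\mathcal B_{x,R})\le\pi_R$, where

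$$\sum_R\pi_Re^{CR}<\infty\quad\text{for every }C. \tag{A1}$$

## Appendix B: Proof of Lemma 2

Let $E=\mathrm{Seal}(S,T)$ be one of the events, with rectangle $\Omega$, background square $\Lambda$, and $\mathbb P(E)\ge\delta$. Put $f=\mathbb P(E\mid\Pi)>0$ and $X=-\log f$. We show that $X$ is tight as $a\to\infty$.

This suffices. For $k$ copies and $M$ large, all $k$ conditional probabilities exceed $e^{-M}$ with probability at least $1/2$. Given $\Pi$, the events are decreasing in independent fields, hence positively correlated [13]. Their intersection has probability at least $e^{-kM}/2$.

**Two extreme shields.** Fix $\varepsilon$ so small that a square of side $4\varepsilon a$ is smaller than the sides of $\Omega$, contains neither $S$ nor $T$, and cannot meet both. On $\mathcal G_{x,R}$ with $R\le\varepsilon a$, let $f^-$ be the value of $f$ when the shield is made of blockers, and $f^+$ its value when it is made of seeds.

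Neither depends on the core. With blockers, an up path cannot meet $\partial Q$, and it cannot join $S$ to $T$ inside $Q$. With seeds, an up path that meets $Q$ can be rerouted along the connected set $\partial Q\cap\Omega$. This set meets $S$ or $T$ whenever $Q$ does.

Monotonicity and property 3 give

$$\max(f^+,\,c_Rf^-)\le f\le f^--c_R(f^--f^+).$$

Put $\lambda_x=\log(f^-/f)$ and $\iota_x=1-f^+/f^-$, and set both to zero off $\mathcal G_{x,R}$. It follows that

$$c_R\,\iota_x\le\lambda_x\le\min\{\iota_x/c_R,\ \log(1/c_R)\}. \tag{B1}$$

**An entropy bound.** This step is a form of the level-one inequality [15]. Fix $\Pi$ and $R$, and let $x$ range over one residue class modulo $5R$, so that the shields are disjoint. Let $D_x$ be the event that the shield at $x$ consists of blockers, and let $p_x\ge c_R$ be its probability.

The $D_x$ are independent, and $\mathbb P(D_x\mid E,\Pi)=p_xe^{\lambda_x}$. By Jensen's inequality,

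$$\sum_x\lambda_xp_xe^{\lambda_x}\le\log\mathbb E\Big[e^{\sum_x\lambda_x\mathbf 1_{D_x}}\,\Big|\,E,\Pi\Big]\le X+\sum_xp_x(e^{\lambda_x}-1).$$

Now use $\lambda e^\lambda-e^\lambda+1\ge\lambda^2/2$, sum over the classes, and apply (B1):

$$\sum_x\iota_x^2\le50R^2c_R^{-3}X. \tag{B2}$$

**The variance.** Let $Y=\min(X,M)$ with $M\ge1$. Let $Y^x$ be its value after resampling $\Pi$ in the unit square centered at $x$. The Efron–Stein inequality [16] states that $\operatorname{Var}Y\le\frac12\sum_x\mathbb E(Y-Y^x)^2$.

The resampling does not change $R_x$. On $\{R_x=R\le\varepsilon a\}$, (B1) gives

$$(Y-Y^x)^2\le c_R^{-2}\,\iota_x^2\,\mathbf 1\{-\log f^-\le M\}.$$

The right side does not depend on the core, so it is independent of $\mathcal B_{x,R}$. If it is nonzero for some $x$, then $X\le M+\log(1/c_R)$. By (B2) and (A1), these terms contribute at most

$$\sum_R50\,\pi_RR^2c_R^{-5}\,(M+\kappa KR)\le CM.$$

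When $R_x=R>\varepsilon a$, the difference vanishes unless $Q(x,2R)$ meets $\Lambda$. Such terms contribute at most $CM^2\sum_{R>\varepsilon a}\pi_R(a+R)^2=o(1)$. Hence $\operatorname{Var}Y\le CM+o(1)$.

Finally, $\mathbb Ef\ge\delta$ gives $\mathbb P(X\le x_0)\ge\delta/2$ with $x_0=\log(2/\delta)$. For $M>x_0$,

$$\tfrac\delta2\,\mathbb P(X\ge M)\,(M-x_0)^2\le\operatorname{Var}Y\le CM+o(1),$$

which proves tightness. ∎

## Appendix C: Proof of Lemma 3

By induction, keeping the unused events in $\mathcal E$, it suffices to treat two arcs. We assume $S_1\nrightarrow T$, $S_2\nrightarrow T'$ and $\mathcal E$.

Fix $\varepsilon$ small compared with all the figures and the distances between sources and their targets. At a cost $o(1)$, assume that all cells meeting $\Lambda$ have diameter at most $\varepsilon a$, and that $R_x\le\varepsilon a$ for all $x$ within $a$ of $\Lambda$.

**A single contact.** Take the graph of $\Omega$-neighbors, and add vertices $\alpha_0,\alpha_1,\alpha_2$ joined to the sites of $T_0,S_1,S_2$ respectively. It stays planar if a further vertex is joined to all three $\alpha_i$. Since a planar graph has no $K_{3,3}$ minor, we obtain:

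(P) *Given three disjoint connected sets containing $\alpha_0,\alpha_1,\alpha_2$ respectively, no two further connected sets, disjoint from them and from each other, are both adjacent to all three.*

Let $A_1=A_\Omega(S_1)$. Build $A_2$ like $A_\Omega(S_2)$, but never add a site of $A_1$. Both lie in $A_{12}=A_\Omega(S_1\cup S_2)$, and each $A_i\cup\{\alpha_i\}$ is connected.

A *contact* is a live site outside $A_1\cup A_2$ that is adjacent to both. Let $W$ be the component of $\alpha_0$ in the subgraph formed by $\alpha_0$, the sites of $T_1$, and the live non-contact sites outside $A_1\cup A_2$. By hypothesis, no site of $T_1$ is a contact or lies in $A_1\cup A_2$. By (P), at most one contact is adjacent to $W$.

Let $v\in W$ be a live site. It is not a site of either source. Its live neighbors outside $W$ are contacts or lie in one and the same $A_i$, and the latter cannot make it unstable. Therefore:

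(F) *The first site of $W$ added to $A_{12}$ has a contact among its previously added neighbors.*

Every live site of $T$ is in $W$ or is a contact adjacent to $\alpha_0$. So if $A_{12}$ reaches $T$, there is exactly one contact $v_*$ adjacent to $W$. Let $\mathcal F_{x,R}$ be the event that this happens under our assumptions, that $x\in\mathbb Z^2$ is the point nearest to $v_*$, and that $R_x=R$.

**Surgery.** On $\mathcal F_{x,R}$ the site $v_*$ is inner. Let $Z=Z_x$ be the set of inner and shield sites that are sites of $\Omega$. It contains $v_*$ and its $\Omega$-neighbors. It contains no site of $T_1$, because $v_*$ is adjacent to $A_2$ and $S_2\nrightarrow T'$.

The set $Z$ is connected, since it is the set of sites of the connected region $(Q\cup C_t)\cap\Omega$. To see this, take a site of $\Omega$ whose cell meets $\partial Q$ outside $\Omega$. That cell meets $\partial\Omega$ inside $Q(x,t+2w)$, and this part of $\partial\Omega$ is contained in $Q\cup C_t$.

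Now turn the shield sites in $B$ into seeds and the other shield sites into blockers, and replace the core by any configuration. The background is unchanged on non-inner sites, and each avalanche $A_{\Omega'}(S')$ can only shrink there. An avalanche contains an inner site only if its source meets $Q$, in which case its target does not. So $\mathcal E$ still holds.

The argument for (F) still applies to the original set $W\setminus Z$, and $v_*$ is no longer available as a neighbor. Hence the new $A_{12}$ avoids $W\setminus Z$. It contains no site of $T$ in $Z$ either, so $S_1\cup S_2\nrightarrow T$.

**Recovering the location.** In any configuration, let $W^*$ be the component of $\alpha_0$ in the subgraph formed by $\alpha_0$, the sites of $T_1$, and the live sites outside $A_{12}$. Let $\mathcal J_{x,R}$ be the event that:

- $S_1\cup S_2\nrightarrow T$ and $\mathcal E$ hold;
- the shield at $(x,R)$ exists and is frozen, and $Z$ is connected and has no site of $T_1$;
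- $Z$ is adjacent to each of $(A_1\setminus Z)\cup\{\alpha_1\}$, $(A_2\setminus Z)\cup\{\alpha_2\}$ and $W^*\setminus Z$.

The surgery always lands in $\mathcal J_{x,R}$. Only the last condition remains to be checked.

Before the surgery, each $A_i$ contains a neighbor of $v_*$, so it enters $Z$. Consider the first site of $Z$ that it adds. If this is a site of $S_i$, then $Z$ is adjacent to $\alpha_i$, also after the surgery. Otherwise it has a previously added neighbor outside $Z$. All previously added sites are still added after the surgery; for $A_2$ this uses that $A_1\setminus Z$ only shrinks.

Similarly, follow a path through $W$ from $\alpha_0$ to $v_*$ until it first meets $Z$. The part before $Z$ lies in the new $W^*$.

Next, $\mathcal J_{x,R}$ and $\mathcal J_{y,R}$ cannot both hold when $|x-y|_\infty>4R$. If they did, $Z_x$ and $Z_y$ would be disjoint and non-adjacent. Remove both from the disjoint sets $A_1\cup\{\alpha_1\}$, $A_2\cup\{\alpha_2\}$ and $W^*$. These stay connected, because their paths cannot enter $Z_x$ or $Z_y$ through a frozen shield. Each is adjacent to both $Z_x$ and $Z_y$, contradicting (P). Thus

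$$\sum_x\mathbb P(\mathcal J_{x,R})\le(8R+1)^2\,\mathbb P(\{S_1\cup S_2\nrightarrow T\}\cap\mathcal E). \tag{C1}$$

**The cost.** Let $\xi$ consist of all points and fields outside the core, except the fields on the shield. By property 3, $\mathbb P(\mathcal J_{x,R}\mid\xi)\ge c_R$ almost surely on $\mathcal F_{x,R}$. Also $\mathcal F_{x,R}\subseteq\mathcal B_{x,R}$, which is independent of $\xi$. Therefore

$$\mathbb P(\mathcal F_{x,R})\le\pi_R\,\mathbb P\big[\mathbb P(\mathcal J_{x,R}\mid\xi)\ge c_R\big]\le\pi_Rc_R^{-1}\,\mathbb P(\mathcal J_{x,R}).$$

Summing over $x$ and $R$ with (C1), the probability of the hypotheses is at most

$$\Big[1+\sum_R\pi_Rc_R^{-1}(8R+1)^2\Big]\,\mathbb P(\{S_1\cup S_2\nrightarrow T\}\cap\mathcal E)+o(1).$$

The bracket is finite by (A1) and does not depend on $a$. ∎
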